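\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Non-embedded immersions by first eigenfunctions]{Non-embedded minimal surfaces immersed by first eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the converse of Yau's first eigenvalue conjecture. There are closed minimal surfaces in the round three-sphere, both orientable and nonorientable, which cross themselves transversally, are not multiple covers, and have first Laplace eigenvalue $2$. They are built from fifteen Clifford tori by resolving some, but not all, of their circles of intersection.

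As a consequence, there are Riemann surfaces for which the minimizer of the Willmore energy among conformal immersions is unique up to M\"obius transformations, in every codimension, and is not embedded.
\end{abstract}
\maketitle

\section{Introduction}

On a closed minimal surface in the unit sphere $\Sph^3$, the coordinate functions are eigenfunctions of the Laplacian with eigenvalue $2$. The surface is said to be \emph{immersed by first eigenfunctions} if its first nonzero eigenvalue $\lambda_1$ equals $2$. Yau conjectured that this holds for every embedded minimal surface \cite[Problem 100]{Yau}. Choi and Wang \cite{CW} proved that $\lambda_1\geq1$, and the conjecture has been checked for many families, for example in \cite{CS09,KM}. In this note we settle the converse question: must a minimal surface which is immersed in $\Sph^3$ by first eigenfunctions be embedded?

The answer is yes for spheres, by Almgren \cite{Alm}, and for tori, by Montiel and Ros \cite{MR}. Karpukhin, Kusner, McGrath and Stern proved it for surfaces having a reflection with quotient of genus zero \cite[Section 5]{KKMS}. This is how they obtain embedded minimal surfaces from eigenvalue optimization, as Fraser and Schoen \cite{FS} had done for free boundary surfaces of genus zero. To our knowledge the general question has remained unanswered.

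Multiple covers should be left out of the discussion; branched covers of $\Sph^2$ by first eigenfunctions do exist \cite{NS}. We call an immersion \emph{almost injective} if the points which share their image with another point form a set of measure zero. Our first result says that the converse fails even within this class.

\begin{theorem}\label{thm:orientable}
There are closed orientable surfaces of arbitrarily large genus which admit an almost injective minimal immersion into $\Sph^3$ with $\lambda_1=2$ and with a transverse self-intersection. The first eigenspace is spanned by the four coordinate functions.
\end{theorem}

A closed nonorientable surface has no embedding into $\Sph^3$ at all. The eigenvalue condition does not detect even this obstruction.

\begin{theorem}\label{thm:nonorientable}
Theorem \ref{thm:orientable} also holds with ``nonorientable'' in place of ``orientable''.
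\end{theorem}

By Courant's nodal domain theorem, every great sphere cuts each of these surfaces into exactly two components. So the two-piece property, which Ros \cite{Ros} established for embedded minimal surfaces, does not characterize them either.

Our last result concerns the Willmore energy $\mathcal W=\int(1+|H|^2)$ of surfaces in $\Sph^m$, where $H$ is half the trace of the second fundamental form. It combines Theorem \ref{thm:orientable} with the argument of Li and Yau \cite{LY} (see also \cite{MR}).

\begin{theorem}\label{thm:willmore}
There are closed Riemann surfaces $M$ such that, for every $m\geq3$, the Willmore energy attains its minimum among conformal immersions $M\to\Sph^m$, the minimizer is unique up to M\"obius transformations, and it is not an embedding.
\end{theorem}

The proofs have three ingredients:
\begin{enumerate}
\item a Plateau problem for a long, thin geodesic octagon;
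\item an eigenvalue count on a net of great circles;
\item a length--area argument, which transfers the count from the net to the surfaces.
\end{enumerate}

For (1) we use Lawson's method of Schwarz reflection \cite{Law}. The Hopf preimage of the mirrors of a reflection group of $\Sph^2$ is a union of Clifford tori. Embedded desingularizations of such unions were constructed by Choe and Soret \cite{CS16}, Bai, Wang and Wang \cite{BWW}, and Kapouleas and Wiygul \cite{KW17,KW23}; see also Ketover \cite{Ket}. From these works we take the idea of solving a Plateau problem between the tori and reflecting across horizontal great circles. The difference is that our octagon has two edges on a circle of intersection, so that the crossing along this circle survives.

Leaving crossings unresolved lowers the eigenvalues, and (2) shows that there is room for this. The Hopf quotient has curvature $4$, so linear functions on the quotient have eigenvalue $4$ along its great circles, whereas we only need to stay above $2$. In one case of the count we use the reflection argument of Choe and Soret \cite{CS09}.

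In (3) we average across thin strips, as in the convergence of thin domains to metric graphs \cite{KZ,RS}. We do this in conformal coordinates, where the Dirichlet integral is that of a flat rectangle. No curvature estimate or description of the handles is needed.

\subsection{A more precise result}

We list eigenvalues with multiplicity as $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$. Theorems \ref{thm:orientable}--\ref{thm:willmore} will be deduced from the following statement.

\begin{theorem}\label{thm:main}
For each integer $n\geq3$ there are a closed, connected, oriented surface $M_n$ of genus $5280n+1$ and a minimal immersion $F_n:M_n\to\Sph^3$ with the following properties.
\begin{enumerate}[(i)]
\item Two points of $M_n$ have the same image and different tangent planes.
\item If $n$ is odd, then $F_n$ is almost injective. If $n$ is even, then $F_n$ is invariant under a free orientation-reversing involution, and the induced immersion of the quotient is almost injective.
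\item For the induced metrics, $\liminf_{n\to\infty}\lambda_5(M_n)>2$.
\end{enumerate}
\end{theorem}

\begin{remark}
We prove (iii) by compactness, so we do not obtain an explicit $n$, and we do not know the least genus of a counterexample. Our results have no bearing on the truth of Yau's conjecture itself.
\end{remark}

\subsection{Paper outline}
Section \ref{sec:prelim} fixes the geometric setting and records two inequalities. The immersions are constructed in Section \ref{sec:construction}. Section \ref{sec:net} contains the count on the net, and Section \ref{sec:surfaces} passes to the surfaces and concludes the proofs. Boundary regularity of the Plateau solution is treated in Appendix \ref{sec:regularity}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Hopf fibration and half-turns}

Regard $\Sph^3$ as the unit sphere of $\C^2$, with Hermitian product $\langle\cdot,\cdot\rangle$. The quotient by the action $x\mapsto e^{it}x$ is the round two-sphere $B$ of radius $\frac12$, and the projection $\Pi:\Sph^3\to B$ is a Riemannian submersion. Thus $B$ has area $\pi$ and its great circles have length $\pi$. The preimage of a great circle is a Clifford torus. A horizontal lift of the boundary of a disc of area $\mathcal A$, starting at $x$, ends at $e^{\pm2i\mathcal A}x$, where the sign depends on the direction of travel \cite{Pin}.

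Every horizontal great circle has the form $C=\{\cos s\,x+\sin s\,y\}$ for a unitary basis $(x,y)$. The \emph{half-turn} about $C$, that is, the rotation through $\pi$, is the antilinear map $r_C(ax+by)=\bar ax+\bar by$. It covers the reflection of $B$ in $\Pi(C)$, and
\begin{equation}\label{eq:shift}
r_C\,e^{it}=e^{-it}r_C,\qquad r_{e^{it}C}=e^{2it}r_C.
\end{equation}
If $C'$ corresponds to the basis $(x,e^{i\alpha}y)$, so that it meets $C$ at angle $\alpha$, then
\begin{equation}\label{eq:rotation}
r_{C'}r_C(ax+by)=ax+e^{2i\alpha}by.
\end{equation}
For $\alpha=\frac\pi2$ this is the half-turn about the fibre through $x$, and it commutes with $r_C$ and $r_{C'}$.

\subsection{The icosahedral tiling and a horizontal arc}

Let $W$ be the full icosahedral group, acting on $B$. Its fifteen mirrors cut $B$ into $120$ triangles with angles $\frac\pi2,\frac\pi3,\frac\pi5$, which $W$ permutes simply transitively. The \emph{order} of a vertex is the number of mirrors through it. There are thirty vertices of order $2$. Each triangle has area $\pi/120$ and perimeter
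\[
\ell:=\frac{2\cdot15\pi}{120}=\frac\pi4 .
\]

Fix one closed triangle $T$. Let $\gamma:[0,\ell]\to\Sph^3$ be a unit-speed horizontal lift of $\partial T$ which starts over the vertex of order $2$. We choose the direction so that
\[
\gamma(\ell)=e^{i\vartheta}\gamma(0),\qquad\vartheta:=\frac{\pi}{60}.
\]
Then $\gamma$ is an embedded arc. It is geodesic on three intervals $I_i=[s_{i-1},s_i]$, where $0=s_0<s_1<s_2<s_3=\ell$. Its angles at $s_1$ and $s_2$ are $\frac\pi p$ and $\frac\pi q$, with $\{p,q\}=\{3,5\}$.

Let $r_i$ be the half-turn about the great circle containing $\gamma(I_i)$, and let $\T_i$ be the Clifford torus over the corresponding mirror. Let $\sigma$ be the half-turn about the fibre through $\gamma(0)$ and $\gamma(\ell)$. The arc $e^{-i\vartheta}\gamma(I_3)$ meets $\gamma(I_1)$ orthogonally at $\gamma(0)$. So \eqref{eq:shift} and \eqref{eq:rotation} show that $\sigma$ commutes with $r_1$ and $r_3$, and that
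\begin{equation}\label{eq:relations}
(r_1r_2)^p=(r_2r_3)^q=1,\qquad r_3r_1\sigma=e^{2i\vartheta}.
\end{equation}

\subsection{Two inequalities}

\begin{lemma}\label{lem:wirtinger}
Suppose that $v\in H^1([0,L];\C)$ satisfies $v(L)=e^{i\alpha}v(0)$, where $|\alpha|\leq\pi$. Then
\[
\int_0^L|v'|^2\geq\frac{\alpha^2}{L^2}\int_0^L|v|^2.
\]
When $\alpha=L=\pi$, equality holds only for linear combinations of $\cos s$ and $\sin s$.
\end{lemma}

\begin{proof}
Expand $v$ in the orthogonal basis $e^{i(\alpha+2\pi k)s/L}$, $k\in\mathbb Z$.
\end{proof}

\begin{lemma}\label{lem:sup}
There is an absolute constant $C$ such that $\|f\|_{L^\infty}\leq C\|f\|_{L^2}$ for every eigenfunction $f$ with eigenvalue at most $3$ on a closed immersed minimal surface in $\Sph^3$.
\end{lemma}

\begin{proof}
The mean curvature vector of the surface in $\mathbb R^4$ has a fixed length. The Michael--Simon inequality \cite{MS} therefore gives $\|v\|_{L^2}\leq C(\|\nabla v\|_{L^1}+\|v\|_{L^1})$ with an absolute constant, and Moser iteration applies.
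\end{proof}

\section{Minimal immersions from geodesic octagons}\label{sec:construction}

Throughout this section $n\geq3$ is fixed, and
\[
\eps:=\frac{2\vartheta}{n}=\frac{\pi}{30n}.
\]

\subsection{The octagon and its group}

Let $P=\Pi^{-1}(T)$. Since $\eps<\vartheta$, the strip
\[
S=\{e^{it}\gamma(s):0\leq s\leq\ell,\ 0\leq t\leq\eps\}
\]
is an embedded disc in $\partial P$. Its metric is $ds^2+dt^2$, so its area is $\ell\eps$. The boundary $\Gamma=\partial S$ is a geodesic octagon. It consists of the three edges of $\gamma$, the three edges of $e^{i\eps}\gamma$, and two edges on the fibre through $\gamma(0)$. Four of its angles are $\frac\pi2$, two are $\frac\pi3$, and two are $\frac\pi5$. The half-turns about its edges are $r_i$, $r_i':=e^{2i\eps}r_i$ and $\sigma$.

To keep track of orientation, from now on we identify each of these half-turns $r$ with the element $(r,-1)$ of $O(4)\times\{\pm1\}$. This group acts on $\Sph^3$ through its first factor. Set
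\[
z:=r_i'r_i=(e^{2i\eps},1),\qquad \kappa:=r_3r_1\sigma=(e^{2i\vartheta},-1),
\]
and define the subgroups
\[
G:=\langle r_1,r_2,r_3,\sigma\rangle,\qquad G_n:=\langle G,z\rangle,\qquad K_n:=\langle z,\kappa\rangle.
\]
Note that $G$ does not depend on $n$. By \eqref{eq:shift}, conjugation by any element of $G_n$ sends $z$ to $z^{\pm1}$ and $\kappa$ to $\kappa^{\pm1}$.

\begin{lemma}\label{lem:group}
The action on $B$ induces isomorphisms $G_n/K_n\cong W\cong G/\langle\kappa\rangle$. The subgroup $\langle z\rangle$ has index two in $K_n$, and $|G_n|=n|G|=7200n$. Moreover $(1,-1)\in G_n$ if and only if $n$ is even.
\end{lemma}

\begin{proof}
Both quotients are generated by $r_1,r_2,r_3$, and by \eqref{eq:relations} these generators satisfy the Coxeter relations of $W$. Both quotients also map onto $W$, so they are isomorphic to it.

The orders of $z$ and $\kappa$ are $30n$ and $60$. We have $\kappa^2=z^n$ and $\kappa\notin\langle z\rangle$, which gives the index and the orders of the groups.

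If $(1,-1)$ lies in $G_n$, then it lies in $K_n$. Now $z^a\kappa^c=(e^{i(2a+nc)\eps},(-1)^c)$ equals $(1,-1)$ exactly when $c$ is odd and $60n$ divides $2a+nc$. This is solvable if and only if $n$ is even.
\end{proof}

\subsection{The Plateau solution}

The solid torus $P$ is the intersection of three domains bounded by the minimal tori $\T_i$, and its dihedral angles are less than $\pi$. We use the following theorem of Meeks and Yau \cite[Theorem 1]{MY}. In a compact three-manifold with piecewise smooth mean convex boundary of this kind, a null-homotopic Jordan curve in the boundary spans a disc of least area, and this disc is minimal and embedded. Let $D\subset P$ be such a disc for $\Gamma$. Comparison with $S$ gives
\begin{equation}\label{eq:area}
\Area(D)\leq\ell\eps.
\end{equation}
The next lemma is proved in Appendix \ref{sec:regularity}.

\begin{lemma}\label{lem:regularity}
The disc $D$ has the following properties.
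\begin{enumerate}[(a)]
\item Its interior lies in the interior of $P$.
\item The half-turn about an edge continues $D$ across the open edge as an immersed minimal surface. If the edge lies in $\T_i$, then $D$ is transverse to $\T_i$ along the open edge.
\item At a vertex of angle $\frac\pi m$, the $2m$ copies of $D$ obtained by successive half-turns form an immersed minimal surface. Its tangent plane at the vertex is spanned by the two edges.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}(i) and (ii)}

Let $M_n$ be the quotient of $G_n\times D$ in which $(g,x)$ is identified with $(gr,x)$ whenever $x$ lies on an edge with half-turn $r$. Put $F_n(g,x)=gx$. At a vertex of angle $\frac\pi m$, the two half-turns generate a dihedral group of order $2m$. Hence $M_n$ is a closed surface, and $F_n$ is a minimal immersion by Lemma \ref{lem:regularity}. The group $G_n$ acts on $M_n$ isometrically by left multiplication.

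The surface is connected, because the half-turns generate $G_n$. It is oriented by the sign of $g$, because adjacent copies of $D$ have opposite signs. Counting faces, edges and vertices gives
\[
\chi(M_n)=|G_n|\Big(1-\frac82+\frac44+\frac26+\frac2{10}\Big)=-10560n,
\]
so the genus is $5280n+1$.

For (i), let $x=\gamma(0)$. By Lemma \ref{lem:regularity}(c), $F_n$ is tangent to $\T_1$ at $(1,x)$. Consider the edge $E=\{e^{it}\gamma(\ell):0\leq t\leq\eps\}$. The half-turns $r_3$ and $r_3'$ act on the fibre through $x$ as the reflections in the endpoints of $E$. So the images of $E$ under $\langle r_3,r_3'\rangle$ cover this fibre, and we may write $x=gy$ with $y\in E$ and $g\in\langle r_3,r_3'\rangle$.

The element $g$ preserves $\T_1$, since the first and third mirrors are perpendicular. Moreover $D$ is not tangent to $\T_1$ at $y$. This is Lemma \ref{lem:regularity}(b) if $y$ is interior to $E$, while at the endpoints $D$ is tangent to $\T_3$. Thus $(1,x)$ and $(g,y)$ have the same image and different tangent planes. The argument also shows that $F_n(M_n)$ contains the fibres over all thirty vertices of order $2$.

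For (ii), note that the interior of $gD$ is a connected, properly embedded, real analytic surface in the interior of $gP$. Two such surfaces either coincide or meet in a set of zero area. Suppose that $gD=g'D$. Then $g^{-1}g'$ preserves $P$, so it acts as a scalar $e^{it}$, and it preserves $\Gamma$. A fibre over an interior point of a side of $T$ meets $\Gamma$ in two points at distance $\eps<\pi$. Therefore $e^{it}=1$, that is, $g^{-1}g'=(1,\pm1)$.

If $n$ is odd, Lemma \ref{lem:group} gives $g=g'$, so $F_n$ is almost injective. If $n$ is even, $(1,-1)$ acts on $M_n$, preserves $F_n$ and reverses orientation. It acts freely, since the stabilizer of any point injects into $O(4)$. The induced immersion of the quotient is almost injective. \qed

\section{Eigenvalue bounds on the horizontal net}\label{sec:net}

As $n\to\infty$, the disc $D$ collapses to $\gamma$, and eigenfunctions on $M_n$ will give rise to functions on $G\times[0,\ell]$. In this section we study the possible limits. The integer $j$ below will be the frequency along the fibres, and $b$ the parity under the sign.

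\begin{definition}
For $j\in\{-1,0,1\}$ and $b\in\{0,1\}$, let $H_{j,b}$ be the space of functions $\phi:G\times[0,\ell]\to\C$ which are of class $H^1$ in the second variable and satisfy
\begin{align}
\phi(gr_i,s)&=\phi(g,s)&&\text{for }s\in I_i,\label{eq:sides}\\
\phi(g\sigma,s)&=\phi(g,s)&&\text{for }s\in\{0,\ell\},\label{eq:ends}\\
\phi(\kappa g,s)&=(-1)^be^{2ij\vartheta}\phi(g,s)&&\text{for all }s.\label{eq:character}
\end{align}
We write $\|\phi\|^2=\sum_{g\in G}\int_0^\ell|\phi(g,s)|^2\,ds$.
\end{definition}

\begin{proposition}\label{prop:net}
Let $V\subset H_{j,b}$ be a complex subspace on which $\|\phi'\|^2\leq(2-j^2)\|\phi\|^2$. Then $V=0$ if $b=1$. If $b=0$, then $\dim V\leq1$ for $j=0$ and $\dim V\leq2$ for $j=\pm1$.
\end{proposition}

\begin{proof}
\emph{Case 1: $b=1$.} Given $g\in G$, let $g'=g\sigma r_1$. By \eqref{eq:sides} and \eqref{eq:ends}, $\phi(g',0)=\phi(g,0)$. Since $\sigma r_1=r_3\kappa$, we also have $g'=\kappa^{\pm1}gr_3$, and therefore
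\[
\phi(g',s_2)=-e^{\pm2ij\vartheta}\phi(g,s_2).
\]
The restrictions of $\phi(g,\cdot)$ and $\phi(g',\cdot)$ to $[0,s_2]$ thus join at $0$ to a function to which Lemma \ref{lem:wirtinger} applies, with $L=2s_2$ and $|\alpha|=\pi-2|j|\vartheta$. Summing over $g$ gives
\[
\sum_g\int_0^{s_2}|\phi'|^2\geq\Big(\frac{\pi-2|j|\vartheta}{2s_2}\Big)^2\sum_g\int_0^{s_2}|\phi|^2.
\]
Using $g'=g\sigma r_3=\kappa^{\pm1}gr_1$ instead, we obtain the same inequality on $[s_1,\ell]$, with $\ell-s_1$ in the denominator in place of $s_2$. The two intervals cover $[0,\ell]$, and both are shorter than $\frac\pi4$. Adding the inequalities, we find that every nonzero $\phi\in H_{j,1}$ satisfies
\[
\|\phi'\|^2>\frac12\Big(2-\frac{|j|}{15}\Big)^2\|\phi\|^2\geq(2-j^2)\|\phi\|^2.
\]
Hence $V=0$.

For the remaining cases we transplant $\phi\in H_{j,0}$ to the fifteen tori by setting
\[
\Phi(e^{it}g\gamma(s))=e^{ijt}\phi(g,s),\qquad0<s<\ell.
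\]
Each $W$-orbit meets $T$ exactly once, and the stabilizer of a point of $T$ is generated by the reflections in the sides containing it. Together with \eqref{eq:sides}, \eqref{eq:character} and Lemma \ref{lem:group}, this shows that $\Phi$ is well defined and continuous on the union of the tori, away from the fibres over the vertices of order $2$. By \eqref{eq:ends}, the restriction of $\Phi$ to any one torus extends continuously across these fibres. (The two tori through such a fibre may give different values.) Every edge of the tiling is covered equally often by $G\times[0,\ell]$. So, up to a common factor, $\|\phi\|^2$ and $\|\phi'\|^2$ are the sums of $\int|\Phi|^2$ and $\int|\Phi'|^2$ over horizontal lifts of the fifteen mirrors.

\emph{Case 2: $b=0$ and $j=\pm1$.} After complex conjugation we may assume that $j=1$. The lift of a mirror has length $\pi$ and runs from a point $x$ to $-x$, and $\Phi(-x)=-\Phi(x)$. By Lemma \ref{lem:wirtinger}, $\int|\Phi'|^2\geq\int|\Phi|^2$ on each lift. If $\phi\in V$, then equality holds for every mirror $c$. It follows that $\Phi$ agrees on $\Pi^{-1}(c)$ with a complex linear function $L_c:\C^2\to\C$.

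Suppose that $c$ and $c'$ meet at a vertex of order $3$ or $5$. They also meet at the antipodal vertex, which has the same order. The fibres over these two points span $\C^2$, so $L_c=L_{c'}$. Thus the three sides of each triangle carry the same linear function. Adjacent triangles share a side, so $L_c$ does not depend on $c$. Hence $\dim V\leq2$.

\emph{Case 3: $b=j=0$.} Now $\Phi$ is a function on the mirrors themselves. The form $\|\phi'\|^2$ has discrete spectrum on $H_{0,0}$ and is $W$-invariant. By the min-max principle, it is enough to show that an eigenfunction $\Phi$ with eigenvalue at most $2$ is constant.

Let $w$ be the reflection in a mirror $c$. The function $\Psi=\Phi-\Phi\circ w$ lies in the same eigenspace and vanishes on $c$. On any other mirror $c'$, it vanishes at both points of $c\cap c'$. Indeed, at a vertex of order $3$ or $5$ the function $\Phi$ is single-valued, and at a vertex of order $2$ the reflection $w$ preserves $c'$. These two points cut $c'$ into arcs of length $\frac\pi2$, so $\int_{c'}|\Psi'|^2\geq4\int_{c'}|\Psi|^2$. Summing over $c'$ forces $\Psi=0$.

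Therefore $\Phi$ is $W$-invariant, which means that $\phi(g,s)$ is independent of $g$. So $\phi$ is a Neumann eigenfunction of $[0,\ell]$. The first nonzero Neumann eigenvalue is $(\pi/\ell)^2=16$, so $\phi$ is constant.
\end{proof}

\section{Eigenvalue bounds on the surfaces}\label{sec:surfaces}

In this section, $o(1)$ refers to the limit $n\to\infty$, and $C$ denotes constants independent of $n$.

\subsection{The disc as a conformal rectangle}

There are a number $\ell_n>0$ and a conformal parametrization
\[
u_n:R_n=[0,\ell_n]\times[0,\eps]\to D
\]
which maps the bottom side to $\gamma$, the top side to $e^{i\eps}\gamma$, and $(0,0)$ to $\gamma(0)$. Write the induced metric as $\rho_n^2(ds^2+dt^2)$. Define increasing homeomorphisms $\beta_n,\tilde\beta_n:[0,\ell_n]\to[0,\ell]$ by
\[
u_n(s,0)=\gamma(\beta_n(s)),\qquad u_n(s,\eps)=e^{i\eps}\gamma(\tilde\beta_n(s)).
\]

\begin{proposition}\label{prop:rectangle}
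We have $\ell_n\to\ell$ and $\eps^{-1}\int_{R_n}(\rho_n-1)^2\to0$. Moreover $\beta_n(s)-s$ and $\tilde\beta_n(s)-s$ tend to zero uniformly.
\end{proposition}

\begin{proof}
We first bound from below the length of the image of a vertical segment. Suppose that $|\gamma(s)-e^{i\eps}\gamma(s')|\leq\eps$. Since $\gamma$ is bi-Lipschitz, $|s-s'|\leq C\eps$. Since $\gamma$ is horizontal, $\langle\dot\gamma,\gamma\rangle=0$, and hence $\langle\gamma(s'),\gamma(s)\rangle=1+O(\eps^2)$. Consequently
\[
|\gamma(s)-e^{i\eps}\gamma(s')|\geq\big|\operatorname{Im}\langle e^{i\eps}\gamma(s'),\gamma(s)\rangle\big|\geq\eps-C\eps^2.
\]
So every vertical segment has an image of length at least $(1-o(1))\eps$.

Next, the monotonicity formula and \eqref{eq:area} show that $D$ lies within distance $C\sqrt\eps$ of $\gamma$. The image of a horizontal segment is a path in $D$ whose endpoints are within $\eps$ of $\gamma(0)$ and $\gamma(\ell)$. A sequence of such paths with bounded length subconverges, after reparametrization, to a path in the arc $\gamma$ joining its endpoints. By lower semicontinuity of length, every horizontal segment has an image of length at least $(1-o(1))\ell$.

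Integrating the two bounds gives $\int_{R_n}\rho_n\geq(1-o(1))\,\eps\max\{\ell,\ell_n\}$. On the other hand $\int_{R_n}\rho_n^2\leq\ell\eps$ by \eqref{eq:area}. Expanding the square, we obtain
\[
\frac1\eps\int_{R_n}(\rho_n-1)^2+|\ell-\ell_n|\leq o(1)\max\{\ell,\ell_n\},
\]
which proves the first two assertions.

Choose $t_n$ with $\int_0^{\ell_n}(\rho_n(s,t_n)-1)^2\,ds\to0$. The curves $u_n(\cdot,t_n)$ are equicontinuous. Any limit is a $1$-Lipschitz path, defined on $[0,\ell]$, which runs in the arc $\gamma$ from $\gamma(0)$ to $\gamma(\ell)$. It is therefore equal to $\gamma$. For $s$ outside a set of measure $o(1)$, the vertical segment over $s$ has an image of length at most $2\eps$. Hence $\beta_n(s)-s$ and $\tilde\beta_n(s)-s$ tend to zero in measure. As $\beta_n$ and $\tilde\beta_n$ are monotone, the convergence is uniform.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(iii)}

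Suppose that $\lambda_5(M_n)\leq2+o(1)$ along a subsequence. We pass to further subsequences without comment.

The group $K_n$ is abelian and acts isometrically. So there are six orthonormal complex eigenfunctions on $M_n$, with eigenvalues at most $2+o(1)$, each of which transforms by a character of $K_n$. A character sends $z$ to $e^{2ij\eps}$ for some integer $j$ with $2|j|\eps\leq\pi$. Since $\langle z\rangle$ has index two, the character is
\[
(e^{it},\eta)\longmapsto e^{ijt}\eta^b
\]
for some $b\in\{0,1\}$. We say that a function transforming by this character has \emph{type} $(j,b)$.

Let $f=f_n$ be a linear combination, of unit $L^2$ norm, of those among the six eigenfunctions which have one given type $(j,b)$. By Lemma \ref{lem:sup}, $|f|\leq C$. Using $u_n$, we regard $f$ as a function $f(g,s,t)$ on $G_n\times R_n$. All integrals below are taken with respect to $ds\,dt$. Conformal invariance of the Dirichlet integral gives
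\begin{equation}\label{eq:energy}
\sum_{g\in G_n}\int_{R_n}\big(|\partial_sf|^2+|\partial_tf|^2\big)\leq2+o(1).
\end{equation}
The product $\eps|G_n|$ is independent of $n$. So Proposition \ref{prop:rectangle} gives $|G_n|\int_{R_n}|\rho_n^2-1|\to0$, and since $f$ is bounded,
\begin{equation}\label{eq:mass}
\sum_{g\in G_n}\int_{R_n}|f|^2=1+o(1).
\end{equation}

\emph{Step 1: The vertical energy.} Fix a small $\delta>0$ and put $J_i=[s_{i-1}+\delta,s_i-\delta]$. By Proposition \ref{prop:rectangle}, $\beta_n$ and $\tilde\beta_n$ map $J_i$ into $I_i$ when $n$ is large. Then, for $s\in J_i$,
\begin{equation}\label{eq:glue}
f(g,s,0)=f(gr_i,s,0),\qquad f(g,s,\eps)=f(gr_i',s,\eps).
\end{equation}
Follow the vertical segment over $s$ upwards in the copy $g$, and then downwards in the copy $gr_i'$. This path has length $2\eps$ in the flat metric. It starts at $(g,s,0)$ and ends at $(gr_i'r_i,s,0)=(z^{\pm1}g,s,0)$, so along it $f$ is multiplied by $e^{\pm2ij\eps}$. We apply Lemma \ref{lem:wirtinger}, integrate over the $J_i$ and sum over $g$. The values of $s$ outside the $J_i$ contribute at most $C\delta+o(1)$ to \eqref{eq:mass}. Therefore
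\[
\sum_{g\in G_n}\int_{R_n}|\partial_tf|^2\geq j^2\big(1-C\delta-o(1)\big).
\]
With \eqref{eq:energy}, this shows that $|j|\leq1$ for large $n$. We may thus assume that the types of the six eigenfunctions do not depend on $n$. Since $\delta$ is arbitrary,
\begin{equation}\label{eq:horizontal}
\sum_{g\in G_n}\int_{R_n}|\partial_sf|^2\leq2-j^2+o(1).
\end{equation}

\emph{Step 2: Averaging.} Let $\hat f(g,s)=\eps^{-1}\int_0^\eps f(g,s,t)\,dt$, and define
\[
\phi_n(g,s)=\hat f(g,s\ell_n/\ell),\qquad(g,s)\in G\times[0,\ell].
\]
By the Poincar\'e inequality in $t$ and \eqref{eq:energy}, we have $\sum_{g\in G_n}\int_{R_n}|f-\hat f|^2\leq C\eps^2$. The functions $|\hat f|$ and $|\partial_s\hat f|$ are $K_n$-invariant. By Lemma \ref{lem:group}, the sum of a $K_n$-invariant quantity over $G_n$ is $n$ times its sum over $G$. Since $n\eps=\frac\pi{30}$, it follows from \eqref{eq:mass}, \eqref{eq:horizontal} and the Cauchy--Schwarz inequality that
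\[
\frac\pi{30}\|\phi_n\|^2=1+o(1),\qquad\frac\pi{30}\|\phi_n'\|^2\leq2-j^2+o(1).
\]
Hence $\phi_n$ subconverges, uniformly and weakly in $H^1$, to a function $\phi$ with
\begin{equation}\label{eq:limit}
\|\phi\|^2=\frac{30}\pi,\qquad\|\phi'\|^2\leq(2-j^2)\|\phi\|^2.
\end{equation}
Each $\phi_n$ satisfies \eqref{eq:ends} and \eqref{eq:character}, and so does $\phi$. By \eqref{eq:glue} and \eqref{eq:energy},
\[
\int_{J_i}|\hat f(g,s)-\hat f(gr_i,s)|^2\,ds\leq C\eps.
\]
Letting $n\to\infty$ and then $\delta\to0$ gives \eqref{eq:sides} on the interior of $I_i$. It holds at the endpoints by continuity. Thus $\phi\in H_{j,b}$.

\emph{Step 3: Counting.} Choose the subsequence so that Step 2 produces a limit for each of the six eigenfunctions. Suppose that $m_{j,b}$ of them have type $(j,b)$. The passage from $f$ to $\phi$ is linear, and \eqref{eq:limit} holds for every combination with a fixed unit vector of coefficients. So the limits of type $(j,b)$ span a subspace of $H_{j,b}$ of dimension $m_{j,b}$ which satisfies the hypothesis of Proposition \ref{prop:net}. We conclude that
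\[
6=\sum_{j,b}m_{j,b}\leq1+2+2,
\]
a contradiction. \qed

\subsection{Proof of Theorems \ref{thm:orientable} and \ref{thm:nonorientable}}

The image of $F_n$ contains two disjoint great circles, so it does not lie in a great sphere. The coordinate functions are therefore four independent eigenfunctions with eigenvalue $2$. When $n$ is large we have $\lambda_5(M_n)>2$, and hence $\lambda_1=\dots=\lambda_4=2$. Taking $n$ odd gives Theorem \ref{thm:orientable}.

For $n$ even we pass to the nonorientable quotient, which has Euler characteristic $-5280n$. Its eigenfunctions lift to $M_n$, and the coordinate functions descend. This gives Theorem \ref{thm:nonorientable}. \qed

\subsection{Proof of Theorem \ref{thm:willmore}}

Take $M=M_n$ with $n$ large and odd, equipped with the metric induced by $F_n$. Let $F:M\to\Sph^m$ be a conformal immersion. The energy $\mathcal W$ is M\"obius invariant, and after a M\"obius transformation we may assume that $\int_MF=0$ \cite{LY}. Since $\lambda_1(M)=2$,
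\[
\mathcal W(F)\geq\Area(F)=\frac12\int_M|\nabla F|^2\geq\int_M|F|^2=\Area(M)=\mathcal W(F_n).
\]
So $F_n$ is a minimizer. If equality holds, then the components of $F$ are first eigenfunctions. Thus $F=A\circ F_n$ for a real linear map $A$, and the quadratic form $|Ax|^2-|x|^2$ vanishes on the thirty fibres contained in $F_n(M)$.

Write this form as a Hermitian form plus the real part of a complex quadratic form. By Fourier expansion along a fibre, the Hermitian form and the complex quadratic form each vanish on all thirty fibres. A nonzero complex quadratic form vanishes on at most two fibres. The fibres on which a nonzero Hermitian form vanishes lie over a single circle of $B$, and no circle contains all the vertices of order $2$. Hence $A$ is an isometric embedding, and $F$ is congruent to $F_n$. \qed

\appendix

\section{Regularity at the edges and vertices}\label{sec:regularity}

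\begin{proof}[Proof of Lemma \ref{lem:regularity}]
Let $u$ be a conformal parametrization of $D$. It is smooth up to the open edges \cite{HH}. By the reflection principle \cite[Section 3]{Law}, the half-turn about an edge continues it across that edge as a conformal harmonic map. The point to check is that there are no branch points on the boundary.

Choose a smooth function $\psi_i\geq0$ on $P$ which vanishes exactly on $\T_i$, with $d\psi_i\neq0$ there. For a tangent two-plane $\tau$ at a point of $P$, the trace of $\nabla^2\psi_i$ over $\tau$ depends smoothly on $\tau$. It vanishes when $\tau$ is a tangent plane of $\T_i$, because $\T_i$ is minimal. So it is bounded by a multiple of $\psi_i+|(d\psi_i)|_\tau|$. Consequently $h=\psi_i\circ u$ satisfies
\[
|\Delta h|\leq C\big(|du|^2h+|du|\,|\nabla h|\big),
\]
even at branch points. Since $\Gamma\not\subset\T_i$, the function $h$ is not identically zero. The strong maximum principle gives $h>0$ in the interior, which proves (a). Hopf's lemma gives $\nabla h\neq0$ along every open edge contained in $\T_i$. As every edge lies in some $\T_i$, this proves (b).

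For (c), parametrize a neighbourhood of the vertex $x$ in $D$ conformally by a plane sector of angle $\frac\pi m$. Successive reflections produce a conformal harmonic map of a punctured disc with finite energy. It extends smoothly over the puncture \cite{SU}, and so it has an expansion
\[
u(\zeta)=x+\operatorname{Re}(a\zeta^d)+o(|\zeta|^d)
\]
with $d\geq1$ and $a\neq0$ an isotropic vector in the complexified tangent space. The leading term maps onto a plane containing the directions of both edges. It wraps the original sector through an angle $\frac{d\pi}m$ in this plane, and the image lies in the tangent cone of $P$ at $x$.

If $m$ is $3$ or $5$, the plane is horizontal and meets the tangent cone in a sector of angle $\frac\pi m$. So $d=1$. If $m=2$, the plane is tangent to a face of $P$ and meets the tangent cone in a half-plane. So $d\leq2$, and $d=2$ is impossible because the two edges are not collinear. In both cases $u$ is an immersion at the vertex.
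\end{proof}

\end{document}
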